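# The homotopy type of the intersection of two opposite real Bruhat cells

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in any self-opposite flag manifold of a real semisimple group, the intersection of two opposite open Bruhat cells is homotopy equivalent to the space of great circles through a point of an isotropy orbit. For split groups of all types, this expresses the whole integral homology of the real double Bruhat cells $L^{e,w_0}$ and $L^{w_0,w_0}$ through explicit smooth projective varieties.

## 1. Introduction and Main Result

Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be a Cartan decomposition of a real semisimple Lie algebra without compact factors. Let $G$ be its connected adjoint group, and $K\subset G$ the subgroup with Lie algebra $\mathfrak k$. The Killing form makes $\mathfrak p$ a Euclidean space. A unit vector $a\in\mathfrak p$ defines opposite parabolic subgroups $P$ and $P_-$, and the flag manifold $G/P$ is identified with the orbit $O=K\cdot a$ in the unit sphere of $\mathfrak p$. We assume that $-a\in O$. Every proper parabolic subgroup conjugate to its opposite arises in this way.

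For $k\ge3$, let $X_k$ be the space of sequences of flags $(\xi_j)_{j\in\mathbb Z/k}$ such that $\xi_0=P$, $\xi_1=P_-$, and $\xi_j$ is opposite to $\xi_{j+1}$ for all $j$. Thus $X_3$ is the intersection of two opposite open Bruhat cells in $G/P$. If $\mathfrak g$ is split and $a$ is regular, then $X_3$ and $X_4$ are the reduced double Bruhat cells $L^{e,w_0}(\mathbb R)$ and $L^{w_0,w_0}(\mathbb R)$.

The connected components of $L^{e,w_0}(\mathbb R)$ were counted in [SSV] for type $A$, in [R] for $G_2$, and in [Z] for types $D$ and $E$. Gekhtman, Shapiro and Vainshtein [GSV] completed the list: the answer is $(n+5)2^{n-1}$ for $B_n$ and $C_n$, $n\ge4$, and $80$ for $F_4$. Components of $X_3$ for partial flags have since been studied because they restrict Anosov subgroups [DGR, KT].

Much less is known about the components themselves. Their Euler characteristics for $G_2$ were found in [MR]. Alves and Saldanha [AS] built a cell complex of the same homotopy type for $A_n$. They proved that all components are contractible for $n\le4$, and that some have even Euler characteristic for $n\ge5$; see also [AL].

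Here we determine the homotopy type of $X_k$ for all $G$, $P$ and $k$. Put $m=k-2$, and let $Z_k$ be the compact set of all maps $A:\mathbb R\to O$ of the form
$$A(\theta)=\sum_{i=0}^mA_i\cos^{m-i}\theta\,\sin^i\theta,\qquad A_i\in\mathfrak p,\tag1$$
with $A(0)=a$. In particular,
$$Z_3=\{b\in\mathfrak p:\ a\cos\theta+b\sin\theta\in O\ \text{ for all }\theta\}$$
is the space of oriented great circles that pass through $a$ and lie on $O$.

**Theorem 1.** *The spaces $X_k$ and $Z_k$ are homotopy equivalent.*

For the Lagrangian Grassmannian and $k=3$, this says that nondegenerate symmetric matrices have the homotopy type of symmetric involutions. For complete flags in $\mathbb R^n$, the space $Z_3$ consists of the symmetric matrices $b$ for which the spectrum of $a\cos\theta+b\sin\theta$ does not depend on $\theta$.

For $y\in\mathfrak k$, denote by $\mathfrak k_j$ and $\mathfrak p_j$ the eigenspaces of $\operatorname{ad}y$ in $\mathfrak k_{\mathbb C}$ and $\mathfrak p_{\mathbb C}$ with eigenvalue $ij$. Put
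$$Y_k=\{y\in\mathfrak k:\ a\in\mathfrak p_m+\mathfrak p_{m-2}+\dots+\mathfrak p_{-m}\},\qquad
d(y)=\sum_{\ell\ge1}\Big(\sum_{j>2\ell}\dim\mathfrak k_j-\sum_{j>2\ell+m}\dim\mathfrak p_j\Big).$$
For example, $Y_3$ is the set of solutions of $[y,[y,a]]=-a$.

**Theorem 2.** *Let $\mathfrak g$ be split and $a$ regular. Then $Z_k$ is homeomorphic to a complex projective variety. The connected components $F$ of $Y_k$ are smooth complex projective varieties, $d$ is constant and nonnegative on each of them, and*
$$H_i(X_k;\mathbb Z)\cong\bigoplus_FH_{i-2d(F)}(F;\mathbb Z)\qquad\text{for all }i.$$

In particular, the odd Betti numbers of $L^{e,w_0}(\mathbb R)$ and $L^{w_0,w_0}(\mathbb R)$ are even. The varieties $F$ are components of Hessenberg varieties. We have no closed formula for their Betti numbers in general, but in examples they are classical.

**Theorem 3.** *Let $X=L^{e,w_0}(\mathbb R)$.*

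(a) *For $G_2$, $C_3$ and $A_5$, respectively, exactly $1$, $2$ and $8$ components of $X$ are homotopy equivalent to $S^2$. All the other components are contractible.*

(b) *For $C_4$, the homology of $X$ is free, with Poincaré polynomial $72+4t+90t^2+2t^4$.*

(c) *For $C_n$, $n\ge5$, one has $H_1(X)=0$. If $n$ is even, then $H_{n-3}(X)$ has rank at least $2(n-2)$.*

(d) *For $A_7$, the group $H_3(X)$ has rank at least $32$.*

The odd classes in (b) and (d) come from elliptic curves, as in the Bernstein–Kazhdan example in [KL].

Theorem 1 is suggested by wild nonabelian Hodge theory [BB] and by the correspondences between polygons and polynomial differentials in [HTTW, DW]. For complex groups, a comparison of chains of flags with affine Springer fibers was proposed and studied in [STZ, T, BBMY]. Our proof does not rely on these works. It compares two Dirichlet problems for harmonic maps of a disc at high energy.

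## 2. Proofs

Let $\mathcal X$ and $\mathcal Z$ be defined as $X_k$ and $Z_k$, but without fixing $\xi_0$, $\xi_1$ and $A(0)$. We shall construct a homotopy equivalence $\mathcal Z\to\mathcal X$ and then pass to fibers over $O$.

We begin with the geometry of the symmetric space $S=G/K$, with base point $o$. For $p\in S$, let $\hat p\in\exp\mathfrak p$ be the element taking $o$ to $p$. We use it to identify $T_pS$ with $\mathfrak p$. The subsets $O\subset T_pS$ are preserved by $G$ and by parallel transport.

Regard $G/P$ as an orbit in the ideal boundary of $S$, and let $V_\xi$ be the unit vector field pointing to $\xi$. For every $p$, the map $\xi\mapsto V_\xi(p)$ is a diffeomorphism onto $O$. The Busemann function $b_\xi$ is convex. Its gradient is $-V_\xi$, and its Hessian is $|\operatorname{ad}V_\xi|$, the nonnegative square root of $(\operatorname{ad}V_\xi)^2$ on $\mathfrak p$.

Two flags $\xi,\xi'$ are opposite if and only if $V_\xi=-V_{\xi'}$ at some point, and $b_\xi+b_{\xi'}$ attains its minimum at such a point. Opposite pairs form an open $G$-orbit. On it, the function
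$$\delta_p(\xi,\xi')=(b_\xi+b_{\xi'})(p)-\min(b_\xi+b_{\xi'})$$
is continuous, and it is convex in $p$. By homogeneity and compactness of $O$, every sufficiently small $\eta_0>0$ has the property
$$|V_\xi(p)+V_{\xi'}(p)|\le2\eta_0\quad\Longrightarrow\quad\xi,\xi'\text{ are opposite and }\delta_p(\xi,\xi')\le1.\tag2$$
We fix such an $\eta_0$, smaller than the radius of a tubular neighborhood of $O$. We also require that if $V,W\in O$ and $|V-W|\le\eta_0$, then the projection of $V-W$ to $T_VO$ has length at least $|V-W|/2$.

The first lemma is an infinitesimal form of the local-to-global principle of [KLP].

**Lemma 1.** *For each $\eta\in(0,\eta_0]$ there is $\tau>0$ with the following property. Let $c:[0,l]\to S$ be a smooth curve, and let $W(t)\in O$ be a vector field along it with $|c'-W|\le\tau$ and $|\nabla_tW|\le\tau$. If $|V_\xi-W|\le\eta$ at $t=l$, then the same holds for all $t$.*

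*Proof.* Put $V=V_\xi$ and $U=V-W$. Since $|\operatorname{ad}V|V=0$, we have
$$\nabla_tU=-|\operatorname{ad}V|\,c'-\nabla_tW=|\operatorname{ad}V|\,U+O(\tau).$$
The operator $|\operatorname{ad}V|$ vanishes on the normal space to $O$ at $V$ and is positive definite on $T_VO=[\mathfrak k,V]$. So at any point where $|U|=\eta$,
$$\tfrac{d}{dt}|U|^2\ge c_1\eta^2-c_2\tau\eta,$$
with positive constants depending only on $O$. For small $\tau$ the right hand side is positive. Hence $|U|$ cannot descend to $\eta$ from above. ∎

Next we recall some facts on harmonic maps. Let $D$ be the closed unit disc. To a map $f:D\to S$ and a number $R>0$ we attach the field $\varphi=R^{-1}\partial f/\partial z$, with values in $\mathfrak p_{\mathbb C}$. The map is harmonic if $\nabla_{\bar z}\varphi=0$. In this case $q(\varphi)$ is holomorphic for every $K$-invariant polynomial $q$ on $\mathfrak p$, and the Bochner formula reads
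$$\partial_z\partial_{\bar z}|\varphi|^2=|\nabla_z\varphi|^2+R^2\,|[\varphi,\bar\varphi]|^2.\tag3$$
It follows that $|\varphi|^2$ and $\log|\varphi|$ are subharmonic.

The first Dirichlet problem is classical [HKW, J]. A Lipschitz map $g:D\to S$ has a unique *harmonic replacement*, which minimizes the energy among maps with the same boundary values. The replacement is continuous on $D$ and smooth inside. By the maximum principle and interior estimates, uniform convergence of the maps $g$ implies $C^\infty$ convergence of their replacements on compact subsets of the interior. We shall also use that the energy is convex along geodesic homotopies.

For the second problem, let $\mathcal H$ be the space of smooth maps $D\to\mathfrak p_{\mathbb C}$ that are holomorphic inside. Let $f$ be harmonic and smooth on $D$. Pull back the principal bundle $G\to S$ by $f$ and complexify it; the connection makes it a holomorphic $K_{\mathbb C}$-bundle. By the factorization theorem for loop groups [PS, Theorem 8.1.1], there is a unique holomorphic frame that is a $K$-frame along $\partial D$ and equals $\widehat{f(1)}$ at $z=1$. Writing $\varphi$ in this frame, we get an element $\Phi(f,R)\in\mathcal H$. It depends continuously on $(f,R)$ in the $C^\infty$ topology. It has the same invariants as $\varphi$, and is $K$-conjugate to $\varphi$ at each point of $\partial D$.

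**Theorem 4** (Donaldson). *For any $\Phi\in\mathcal H$ and $R>0$ there is a unique smooth harmonic map $f_{\Phi,R}:D\to S$ with $f_{\Phi,R}(1)=o$ and $\Phi(f_{\Phi,R},R)=\Phi$. It depends continuously on $\Phi$.*

The result in [D, Theorem 2] (see also [LM, Proposition 2.1]) is stated for vector bundles: a Higgs bundle on the disc has a unique metric that solves Hitchin's equation and has given boundary values. Let us explain how it yields the above form.

Apply it to the trivial bundle $\mathfrak g_{\mathbb C}$, with Higgs field $R\operatorname{ad}\Phi\,dz$ and the standard metric on $\partial D$. Write the solution as $e^\psi$. The trace of the equation gives $\operatorname{tr}\psi=0$, and uniqueness shows that $\psi$ commutes with the Cartan involution. The Lie bracket is a holomorphic tensor annihilated by the Higgs field. Its squared norm is therefore subharmonic, and so nowhere exceeds its value in the standard metric. On the other hand, along the path of metrics $e^{t\psi}$ this squared norm is strictly convex unless $\psi$ is a derivation. Its derivative at $t=0$ is a multiple of $\operatorname{tr}\psi$, because the structure constants of the compact form in an orthonormal basis are skew and satisfy $\sum_{i,j}c_{ijl}c_{ijl'}=\delta_{ll'}$. Hence $\psi$ is a derivation, and $\psi\in\operatorname{ad}(i\mathfrak k)$.

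The associated flat connection is thus a $G$-connection, and integrating it from $z=1$ gives $f_{\Phi,R}$. Continuity follows from the implicit function theorem, since the linearized operator is positive under Dirichlet conditions.

Note that by uniqueness, any smooth harmonic $f$ with $\Phi(f,R)=\Phi$ equals $\widehat{f(1)}\cdot f_{\Phi,R}$.

We now pass to high energy. Call a sequence of pairs $(f,R)$, with $f$ harmonic, *standard* if $R\to\infty$ and, uniformly on compact subsets of the open disc, the fields $\varphi$ are bounded and
$$q(\varphi)\to q(z^{m/2}a)\quad\text{for every invariant polynomial }q.$$
The choice of the square root does not matter, since $-a\in O$. A family depending on $R$ and on other parameters is standard if every sequence in it with $R\to\infty$ is standard. The conclusions below then hold uniformly in the parameters.

The next lemma is a weak form of asymptotic decoupling; cf. [M].

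**Lemma 2.** *For a standard sequence, $\operatorname{dist}(\varphi,z^{m/2}O)\to0$ and $R^{-1}|\nabla\varphi|\to0$ uniformly on compact subsets of the open disc.*

*Proof.* Let $z_n\to z_*$ with $|z_*|<1$. Consider the maps $u\mapsto f_n(z_n+u/R_n)$, translated by elements of $G$ so that $0$ goes to $o$. They are harmonic and uniformly Lipschitz on discs exhausting $\mathbb C$. So a subsequence converges, with all derivatives, to a harmonic map $\mathbb C\to S$ whose field $\varphi_\infty$ is bounded.

A bounded subharmonic function on $\mathbb C$ is constant. Hence (3) gives $\nabla\varphi_\infty=0$ and $[\varphi_\infty,\bar\varphi_\infty]=0$. The real and imaginary parts of $\varphi_\infty(0)$ commute, so this vector is $K$-conjugate into $\mathfrak a_{\mathbb C}$, where $\mathfrak a\ni a$ is a maximal abelian subspace of $\mathfrak p$. It has the same invariants as $z_*^{m/2}a$. By the Chevalley restriction theorem, it lies in $z_*^{m/2}O$. Since this applies to every subsequence and every choice of $z_n$, both assertions follow. ∎

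Cut $D$ into $k$ sectors $D_j=\{|\arg z-2\pi j/k|\le\pi/k\}$, and put $\omega=e^{2\pi i/k}$. The coordinate $w_j=\frac4k(\omega^{-j}z)^{k/2}$ maps $D_j$ onto a right half-disc. Define $h\ge0$ on $D$ by $h=\operatorname{Re}w_j$ on $D_j$. This function is harmonic in each sector and vanishes on the dividing radii. Its derivative $h_z$ equals $\pm z^{m/2}$ and changes sign across each of these radii.

At points of $D_j$ where $\varphi/h_z$ is close to $O$, let $W_j$ be the nearest point of $O$, regarded as a vector field along $f$. Then $W_{j+1}=-W_j$ on $D_j\cap D_{j+1}$. For a standard sequence, Lemma 2 gives
$$df=R\,(dh\otimes W_j+o(1)),\qquad\nabla W_j=o(R)\tag4$$
on compact subsets of $D_j$ that avoid $0$ and $\partial D$.

Let $r\in(0,1/10)$ be a number to be chosen later, and put $z_j=(1-r)\omega^j$. Choose a small closed disc $\Delta_j$ in the interior of $D_j$, centered at $(1-r/2)\omega^j$, on which $h>h(z_j)$. The following segments, straight in the coordinate $w_j$, will be called *marked*:

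- the segment from $r\omega^j$ to $z_j$;
- the segments from the points of $D_j$ with $|z|=1-2r$ to $z_j$;
- the segments from $z_j$ to the points of $\Delta_j$.

They form a compact family, they avoid $0$ and $\partial D$, and $h$ has positive derivative along each of them.

**Lemma 3.** *Fix $r$ and $\eta\in(0,\eta_0]$. All sufficiently late members of a standard sequence have the following properties.*

(a) *If $|V_\xi-W_j|\le\eta$ at the end of a marked segment in $D_j$, then the same holds along the whole segment.*

(b) *Any flags $\xi_j$ with $|V_{\xi_j}-W_j|\le\eta_0$ at $z_j$ form a point of $\mathcal X$. Moreover, $\delta_{f(z)}(\xi_j,\xi_{j+1})\le1$ for the point $z\in D_j\cap D_{j+1}$ with $|z|=1-2r$.*

*Proof.* Parametrize the image of a marked segment by $t=Rh$. By (4), it satisfies the hypotheses of Lemma 1 with $\tau\to0$. This gives (a). For (b), apply (a) with $\eta=\eta_0$ to the segments from $z$ to $z_j$ and from $z$ to $z_{j+1}$. Since $W_{j+1}(z)=-W_j(z)$, the claim follows from (2). ∎

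In particular, the conditions $V_{\xi_j}(f(z_j))=W_j(z_j)$ define a point $x(f,R)\in\mathcal X$. It depends continuously and $G$-equivariantly on $f$.

To go from flags to harmonic maps, consider quadruples $(x,p,g,R)$, where $x=(\xi_j)\in\mathcal X$, $p\in S$, and $g:D\to S$ is Lipschitz. We give the maps $g$ the uniform topology. Normalize $b_j=b_{\xi_j}$ by $b_j(p)=0$. Call the quadruple *$\varepsilon$-admissible* if $R\ge1/\varepsilon$ and, for all $j$,

(i) $\delta_p(\xi_j,\xi_{j+1})\le\varepsilon R$, that is, $b_j+b_{j+1}\ge-\varepsilon R$ on $S$;

(ii) $b_j\circ g\le-Rh+\varepsilon R$ on $D_j\cap\partial D$;

(iii) $\int_D|dg|^2\le R^2\big(\int_D|dh|^2+\varepsilon\big)$.

Let $T_{x,p,R}$ be the map sending $z\in D_j$ to the point at distance $Rh(z)$ from $p$ on the ray toward $\xi_j$. It satisfies (ii) and (iii) with $\varepsilon=0$.

**Lemma 4.** *Consider a sequence of $\varepsilon$-admissible quadruples with $\varepsilon\to0$, and let $f$ be the harmonic replacement of $g$. Then the sequence $(f,R)$ is standard, and $\varphi-h_zV_{\xi_j}\to0$ in $L^2(D_j)$.*

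*Proof.* The map $f$ also satisfies (ii) and (iii). Put $u_j=R^{-1}b_j\circ f$. Expanding the square and applying Green's formula in each sector, we get
$$\sum_j\int_{D_j}|R^{-1}df-dh\otimes V_{\xi_j}|^2=R^{-2}\int_D|df|^2+\int_D|dh|^2+2\sum_j\int_{\partial D_j}u_j\,\partial_\nu h,$$
where $\nu$ is the outer normal. On a dividing radius, $\partial_\nu h=-|dh|$ for both adjacent sectors. By (i), the radii contribute at most $C\varepsilon$ to the last sum. On $\partial D$ we have $\partial_\nu h\ge0$. By (ii), the arcs contribute at most
$$-\int_{\partial D}h\,\partial_\nu h+C\varepsilon=-\int_D|dh|^2+C\varepsilon.$$
Together with (iii), this shows that the left hand side is $O(\varepsilon)$, which is the second assertion.

The subharmonic functions $|\varphi|^2$ have bounded integrals, so they are locally bounded. The holomorphic functions $q(\varphi)$ are thus locally bounded and tend to $q(z^{m/2}a)$ in measure. Hence they converge locally uniformly. ∎

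Embed $\mathcal Z$ into $\mathcal H$ by $\Phi(e^{2i\theta})=e^{im\theta}A(\theta)$. Let $\mathcal H_\kappa$ consist of all $\Phi\in\mathcal H$ with $\operatorname{dist}(\Phi,z^{m/2}O)\le\kappa$ on $\partial D$.

Suppose that $\Phi_n\in\mathcal H_{\kappa_n}$ and $\kappa_n\to0$. The functions $e^{-im\theta}\Phi_n(e^{2i\theta})$ are bounded, and their frequencies belong to $\{-m,-m+2,\dots\}$. Their imaginary parts tend to zero, so their parts with frequencies above $m$ tend to zero in $L^2$. Consequently, a subsequence of $\Phi_n$ converges in $L^2(\partial D)$ to a point of $\mathcal Z$.

The compact real algebraic set $\mathcal Z$ is a neighborhood retract in the vector space of all expressions (1). Compose a retraction with the orthogonal projection onto this space. For some $\kappa_0>0$ we obtain a continuous retraction $\rho:\mathcal H_{\kappa_0}\to\mathcal Z$ such that
$$\sup_{\Phi\in\mathcal H_\kappa}\|\Phi-\rho\Phi\|_{L^2(\partial D)}\to0\quad\text{as }\kappa\to0.\tag5$$

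For $0<t\le1$ put $f^t(z)=f(tz)$ and $\Phi^t(f,R)=\Phi(f^t,t^{k/2}R)$. The field of the pair $(f^t,t^{k/2}R)$ is $t^{-m/2}\varphi(tz)$. By Lemmas 2 and 4, we can fix $\varepsilon>0$ so small that $\Phi^{1/2}(f,R)\in\mathcal H_{\kappa_0}$ for the harmonic replacement $f$ in any $\varepsilon$-admissible quadruple. Define
$$\beta(x,p,g,R)=\rho\,\Phi^{1/2}(f,R)\in\mathcal Z.$$
Put $R(x)=\varepsilon^{-1}\max\{1,\max_j\delta_o(\xi_j,\xi_{j+1})\}$. We obtain a continuous map
$$\beta:\mathcal X\to\mathcal Z,\qquad\beta(x)=\beta\big(x,o,T_{x,o,R(x)},R(x)\big).$$

**Lemma 5.** *On the space of $\varepsilon$-admissible quadruples, the maps $\beta(x,p,g,R)$ and $\beta(x)$ are homotopic.*

*Proof.* Deform $g$ to $T_{x,p,R}$ along geodesics. Conditions (ii) and (iii) are preserved, by convexity. From then on keep $g=T_{x,p,R}$. Increase $R$ to $\max\{R,R(x)\}$, move $p$ to $o$ along a geodesic, and decrease $R$ to $R(x)$. Condition (i) is preserved because $\delta_p$ is convex in $p$. ∎

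*Proof of Theorem 1.* Let $\Phi\in\mathcal Z$ and $f=f_{\Phi,R}$. Then $|\varphi|=1$ on $\partial D$, so $|\varphi|\le1$ on $D$. Also $q(\varphi)=q(z^{m/2}a)$, since these holomorphic functions agree on $\partial D$. The family $(f_{\Phi,R},R)$ is therefore standard, and for large $R$ we have a map
$$\alpha_R:\mathcal Z\to\mathcal X,\qquad\alpha_R(\Phi)=x(f_{\Phi,R},R).$$

*Step 1: for small $r$ and large $R$, the map $\beta\alpha_R$ is homotopic to the identity.*

We check that the quadruple $(\alpha_R(\Phi),f(0),f,R)$ is $\varepsilon$-admissible. Condition (iii) follows from Lemma 2 and the bound $|\varphi|\le1$.

By Lemma 3(a), $V_{\xi_j}=W_j+o(1)$ along the marked segments ending at $z_j$. By (4), the function $R^{-1}b_j\circ f+h$ varies by $o(1)$ along these segments. This function vanishes at $0$ and is $4$-Lipschitz on $D_j$. Hence it is at most $4r+o(1)$ in absolute value at $r\omega^j$, at $z_j$, and on the arc $|z|=1-2r$ of $D_j$. It is then at most $12r+o(1)$ on $D_j\cap\partial D$. At the ends of the arc $h=0$, so Lemma 3(b) gives
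$$\min(b_j+b_{j+1})\ge-(8r+o(1))R-1.$$
Now fix $r<\varepsilon/12$. Then (i) and (ii) hold for large $R$. By Lemma 5, $\beta\alpha_R$ is homotopic to $\Phi\mapsto\rho\,\Phi^{1/2}(f,R)$.

On the annulus $1/2\le|z|\le1$ put $v=z^{-m/2}\varphi$, which is defined up to sign. The function $\log|v|$ is subharmonic. It vanishes on the outer circle and is $o(1)$ on the inner one. Therefore $|\operatorname{Re}v|^2+|\operatorname{Im}v|^2\le1+o(1)$. The vector $v$ has the same invariants as $a$, and in particular $|\operatorname{Re}v|^2-|\operatorname{Im}v|^2=1$. Hence $\operatorname{Im}v\to0$. Since invariants separate $K$-orbits in $\mathfrak p$, we obtain
$$\operatorname{dist}(v,O)\to0\quad\text{uniformly on the closed annulus.}\tag6$$
So for large $R$, $\rho\,\Phi^t(f,R)$ is defined for all $t\in[1/2,1]$. At $t=1$ it equals $\Phi$. This is the required homotopy.

*Step 2: $\beta$ has a left homotopy inverse.*

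The semialgebraic set $\mathcal X$ has a compact deformation retract $\mathcal X_0$. For $x\in\mathcal X_0$ and large $R$, let $f$ be the harmonic replacement of $T_{x,o,R}$. Put
$$f'=f^{1/2},\qquad R'=2^{-k/2}R,\qquad\Phi=\Phi(f',R').$$
By Lemma 5, the restriction of $\beta$ to $\mathcal X_0$ is homotopic to $x\mapsto\rho\Phi$. It suffices to join $x\mapsto\alpha_{R'}(\rho\Phi)$ to the inclusion $\mathcal X_0\to\mathcal X$.

By Lemmas 2 and 4, the family $(f',R')$ is standard, and $\Phi\in\mathcal H_\kappa$ with $\kappa\to0$ uniformly in $x$. Put $\Phi_t=(1-t)\rho\Phi+t\Phi$ for $0\le t\le1$. The fields of the maps $f_{\Phi_t,R'}$ are bounded, by the maximum principle. Their invariants converge to those of $z^{m/2}a$, by (5) and the Cauchy formula. So this family is standard as well.

For large $R$, the points $x(f_{\Phi_t,R'},R')$ give a homotopy in $\mathcal X$ from $\alpha_{R'}(\rho\Phi)$ to $\hat p^{-1}x(f',R')$, where $p=f'(1)$. Moving $p$ to $o$ along a geodesic, we continue it to $x(f',R')$.

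It remains to join $x(f',R')$ to $x=(\xi_j)$. By Lemmas 2 and 4, the fields $V_{\xi_j}-W_j$ along $f'$ tend to zero in $L^2(\Delta_j)$. So for large $R$, the inequality $|V_{\xi_j}-W_j|\le\eta_0/2$ holds at some point of $\Delta_j$. By Lemma 3(a), it holds at $z_j$. Project the chord from $W_j(z_j)$ to $V_{\xi_j}(f'(z_j))$ onto $O$. This gives a path that depends continuously on $x$ and stays within $\eta_0$ of $W_j(z_j)$. By Lemma 3(b), the corresponding sequences of flags stay in $\mathcal X$.

*Step 3: passage to fibers.*

By Steps 1 and 2, $\beta$ and $\alpha_R$ are homotopy equivalences. The maps $\mathcal Z\to O$, $A\mapsto A(0)$, and $\mathcal X\to O$, $x\mapsto V_{\xi_0}(o)$, are $K$-equivariant, and hence are fiber bundles.

The map $\alpha_R$ commutes with these projections up to homotopy. Indeed, by (6), the vector $W_0(t)$ at the point $f_{\Phi,R}(t)$ is defined for all $t\in[1-r,1]$. The flag to which it points is $\xi_0$ for $t=1-r$, and corresponds to $A(0)$ for $t=1$.

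It follows that the fibers are homotopy equivalent. The first fiber is $Z_k$. The second is the product of $X_k$ and the unipotent radical of $P$, which is contractible. ∎

We turn to the split case.

*Proof of Theorem 2.* The stabilizers of $a$ in $K$ and in $K_{\mathbb C}$ are now finite. So every $A\in Z_k$ has the form $A(\theta)=g(\theta)a$ for a unique path $g$ in $K$ with $g(0)=1$. The element $\sigma=g(\pi)$ satisfies
$$\sigma a=(-1)^ma,\qquad g(\theta+\pi)=g(\theta)\sigma.$$
There are finitely many such $\sigma$, each of finite order. They divide $Z_k$ into open and closed subsets $Z^\sigma$. Fix $\sigma$, choose $y_0\in\mathfrak k$ with $\exp(\pi y_0)=\sigma$, and put $\zeta=e^{i\theta}$, $z=\zeta^2$.

The invariants of the Laurent polynomial $A(\zeta)$ are constant. Since $a$ is regular, $A$ maps $\mathbb C^*$ into $K_{\mathbb C}\cdot a$; see [KR]. This orbit is finitely covered by $K_{\mathbb C}$, so $g$ is a Laurent polynomial in a root of $\zeta$. Hence $l(z)=g(\theta)\exp(-\theta y_0)$ is a based polynomial loop in $K$.

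Such loops are identified with the points of the affine Grassmannian $K_{\mathbb C}[[z]]\backslash K_{\mathbb C}((z))$; see [PS, Chapter 8]. Under this identification, $Z^\sigma$ becomes the closed algebraic subset
$$\{l:\ l\gamma\in\mathfrak p_{\mathbb C}[[z]]\},\qquad\gamma(z)=\zeta^m\exp(\theta y_0)\,a.\tag7$$
Indeed, a real trigonometric polynomial with no frequencies below $-m$ has none above $m$.

We use the following result of [GKM, §§3.2–3.8 of the arXiv version]. Let $\gamma$ be a Laurent polynomial with values in a representation of a connected reductive group, homogeneous of nonnegative degree for a Moy–Prasad grading. Suppose that no nonzero unstable covector annihilates the tangent space to the orbit of $\gamma(1)$. Then the set (7) meets each orbit of the corresponding parahoric subgroup in an iterated affine space bundle over a Hessenberg variety. The latter is the zero set of a transverse section of a homogeneous vector bundle on a flag variety.

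Our $\gamma$ has degree $m/2$ for the grading defined by $iy_0/2$, and $\gamma(1)=a$. The annihilator of $[\mathfrak k_{\mathbb C},a]$ is $\mathfrak a_{\mathbb C}$, which contains no nonzero nilpotent elements. So the result applies.

Let us identify the bases and the fiber dimensions. Let $K^\sigma$ be the connected centralizer of $\sigma$ in $K$. The parahoric subgroup acts on the paths $g$ from the right. It consists of the series $p$ in nonnegative powers of a root of $\zeta$ that satisfy $p(\theta+\pi)=\sigma^{-1}p(\theta)\sigma$ and have constant term in $K^\sigma_{\mathbb C}$. By the Bruhat decomposition, each orbit contains a path $\exp(\theta y)$ with $\exp(\pi y)=\sigma$, and it fibers over the flag variety $K^\sigma\cdot y$.

The Hessenberg variety is cut out of $K^\sigma\cdot y$ by the condition $a\in\sum_{j\ge-m}\mathfrak p_j$. Since $a$ is real and $\sigma a=(-1)^ma$, it equals $Y_k\cap K^\sigma\cdot y$. The equation imposed by (7) on the coefficient of $\zeta^s$ in $p$ has the surjective linear part
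$$\bigoplus_{\ell\ge1}\mathfrak k_{-2\ell-s}\longrightarrow\bigoplus_{\ell\ge1}\mathfrak p_{-2\ell-m-s}$$
induced by $\operatorname{ad}a$. Summing the dimensions of the kernels over $s>0$, we find that the total fiber dimension is $d(y)$. Taking $s=0$, we get
$$\dim_{\mathbb C}F=\sum_{\ell\ge1}(\dim\mathfrak k_{2\ell}-\dim\mathfrak p_{2\ell+m}).\tag8$$

For $y\in Y_k$, the curve $A(\theta)=\exp(\theta y)a$ lies in the compact set $Z_k$, and the linear map $y\mapsto A'(0)=[y,a]$ is injective. So $Y_k$ is bounded, and only finitely many orbits meet (7). Thus (7) is a projective variety, and its continuous bijection onto $Z^\sigma$ is a homeomorphism.

We have filtered $Z_k$ by closed subvarieties $Z_{(i)}$ so that each difference $U=Z_{(i)}\setminus Z_{(i-1)}$ is an iterated affine bundle of rank $d(F)$ over one component $F$. In particular, $H^{BM}_*(U)\cong H_{*-2d(F)}(F)$.

The long exact sequences of this filtration split by a standard argument; cf. [CG]. Let $\Gamma\subset Z_{(i)}\times F$ be the closure of the graph of $U\to F$. Pull a class in $H^*(F)$ back to $\Gamma$, cap it with $[\Gamma]$, and push it forward to $Z_{(i)}$. Followed by restriction to $U$, this map is the isomorphism $H^*(F)\cong H^*(U)\cong H^{BM}_*(U)$. Hence $H_*(Z_{(i)})\to H^{BM}_*(U)$ is a split surjection. Induction on $i$ and Theorem 1 finish the proof. ∎

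It remains to describe $Y_3$ in the cases listed in Theorem 3. We start with type $C_n$. Here $\mathfrak k=\mathfrak u(n)$, and $\mathfrak p$ consists of the symmetric antilinear operators on $\mathbb C^n$. Take for $a$ the operator $J(u)=(a_1\bar u_1,\dots,a_n\bar u_n)$ with distinct $a_i>0$.

Let $e=(e_1,\dots,e_l)$ be a sequence of positive integers with sum $s$. Denote by $Q(e)$ the space of orthogonal decompositions of a coordinate subspace $\mathbb C^s=U_1\oplus\dots\oplus U_l$ such that
$$\dim U_i=e_i,\qquad JU_1\subset U_1+U_2,\qquad JU_i\subset U_{i-1}+U_{i+1}\quad(i\ge2),$$
where $U_{l+1}=0$. For the empty sequence, $Q(e)$ is a point.

**Lemma 6.** *In type $C_n$, the set $Y_3$ is the disjoint union of the products $Q(e)\times Q(e')$. The union is over ordered splittings of $\mathbb C^n$ into two coordinate subspaces and over sequences $e,e'$ whose sums are their dimensions. On the summands $U_1,U_2,U_3,\dots$ of the first subspace, $-iy$ has eigenvalues $\frac12,-\frac32,\frac52,\dots$; on those of the second it has the opposite eigenvalues. Moreover:*

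(a) *$Q(s)$ is a point, and $Q(s-r,r)$ is the Grassmannian of isotropic $r$-planes of a nondegenerate quadratic form on $\mathbb C^s$;*

(b) *$Q(s-r,1^r)$ is the intersection of the $r$ quadrics $\sum a_i^{2j+1}u_i^2=0$, $0\le j<r$, in $\mathbb P^{s-1}$; in particular, $Q(1^s)$ consists of $2^{s-1}$ points;*

(c) *$Q(1,2,1)$ consists of $8$ points, while $Q(1,2)$, $Q(1,3)$ and $Q(1,1,2)$ are empty.*

*Proof.* The equation $[y,[y,J]]=-J$ says that $J$ maps the $\lambda$-eigenspace of $-iy$ into the sum of the eigenspaces for $1-\lambda$ and $-1-\lambda$. Since $J^2$ has simple positive spectrum, $J$ cannot interchange two nonzero orthogonal subspaces.

Join $\lambda$ to $\pm1-\lambda$ by edges. The components of this graph are chains, and loops occur only at $\pm\frac12$. By the preceding remark, the subgraph on the spectrum of $-iy$ has no bipartite component. So the spectrum consists of initial parts of the two chains starting at $\pm\frac12$. The corresponding sums of eigenspaces are $J^2$-invariant, hence are coordinate subspaces. This proves the first assertion.

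In (a), the only condition is $JU_2\perp U_2$.

In (b), let $u$ span the last summand. A closed walk of odd length from the last vertex must use the loop, so it has length at least $2r+1$. Therefore $J^{2j+1}u\perp u$ for $j<r$. Conversely, these equations make $u,Ju,\dots,J^{r-1}u$ independent; otherwise $J$ would interchange the spans of the even and of the odd terms. Orthogonalizing these vectors recovers $U_{r+1},\dots,U_2$. For $r=s-1$, the equations determine the numbers $u_i^2$ up to a common factor, and all of them are nonzero, by the Vandermonde formula.

For $e=(1,2,1)$, let $u$ span $U_3$. We have $JU_2=U_1+U_3$, so $U_2$ is spanned by $Ju$ and $J^{-1}u$. The condition $JU_2\perp U_2$ becomes $\sum a_i^ju_i^2=0$ for $j=-1,1,3$, which defines $8$ points. In the three remaining cases the dimension (8) is negative. ∎

*Proof of Theorem 3.* In type $C_n$, if $-iy$ has eigenvalues $\lambda_1,\dots,\lambda_n$, then its eigenvalues on $\mathfrak k_{\mathbb C}$ are $\lambda_i-\lambda_j$, and those on $\mathfrak p_{\mathbb C}$ are $\pm(\lambda_i+\lambda_j)$, $i\le j$. For $n\ge4$ it follows that $d=0$ for the pairs $(e,e')$ in the table. The last column counts components over all coordinate splittings and both orders of the pair.

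| $e$ | $e'$ | variety | components |
|---|---|---|---|
| $(s)$ | $(n-s)$ | point | $2^n$ |
| $(s-r,r)$, $1\le r\le s/2$ | $(n-s)$ | isotropic Grassmannian | $(n+1)2^{n-1}-2$ |
| $(n-2,1,1)$ | empty | intersection of two quadrics in $\mathbb P^{n-1}$ | $2$ |
| $(1^n)$ | empty | $2^{n-1}$ points | $2^n$ |

The second line uses that the Grassmannian has two components when $s=2r$ and one otherwise. The total is $(n+5)2^{n-1}$, which is the number of components of $X$ found in [GSV]. By Theorem 2, the table therefore contains every $F$ with $d=0$.

A smooth intersection of two quadrics in $\mathbb P^{n-1}$ is an elliptic curve for $n=4$ and is simply connected for $n\ge5$. For even $n$, its middle Betti number is $n-2$. This proves (c).

For $n=4$, the table contributes $72+4t+18t^2+2t^4$. By Lemma 6, the remaining nonempty pieces come from the pairs
$$\big((1,2,1),\varnothing\big),\qquad\big((1,1,1),(1)\big),\qquad\big((1,1),(1,1)\big),$$
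taken in either order. They consist of $16$, $32$ and $24$ points, all with $d=1$. This adds $72t^2$ and proves (b).

If $d$ vanishes identically, then $Z_3$ is homeomorphic to $Y_3$, by the proof of Theorem 2. For $C_3$, Lemma 6 gives $28$ points and $2$ conics, all with $d=0$.

Now let $\mathfrak g=\mathfrak{sl}_n(\mathbb R)$ with $n$ even, so that $a$ is a symmetric matrix with simple spectrum $\{\pm a_i\}$. For $y\in Y_3$, the matrix $a$ shifts the eigenvalues of $-iy$ by $\pm1$. Every $a$-invariant subspace of $\mathbb C^n$ is defined over $\mathbb R$. Hence $\mathbb R^n=V'\oplus V''$, where the eigenvalues of $-iy$ lie in $\frac12+\mathbb Z$ on $V'$ and in $\mathbb Z$ on $V''$. The matrix $\sigma=\exp(\pi y)$ anticommutes with $a$, so both subspaces are sums of the planes belonging to the pairs $\pm a_i$.

If $\dim V'=2s$, then $\sigma|_{V'}$ is one of $2^s$ complex structures. For it, $y$ is linear and $a$ is antilinear. Thus $y|_{V'}$ runs over $2^s$ copies of the union of all $Q(e)$ with sum $s$.

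On $V''$, $\sigma$ is an involution whose $(-1)$-eigenspace has even dimension, equal to $\frac12\dim V''$. So $\dim V''$ is divisible by $4$. If $\dim V''=4$, there are $4$ choices of $\sigma$. Let $y$ rotate its two eigenplanes with speeds $\mu$ (even) and $\mu'$ (odd). The map between these planes induced by $a$ is not conformal, so $|\mu+\mu'|=|\mu-\mu'|=1$. Hence $\mu=0$ and $\mu'=\pm1$, which gives $8$ points.

For $n=6$ we obtain $8$ copies of $Q(3)\sqcup Q(2,1)\sqcup Q(1,1,1)$ and $3\cdot2\cdot8$ further points. This makes $88$ points and $8$ conics. Since $X$ has $96$ components [SSV], all of them have $d=0$. For $n=8$, the set $Y_3$ contains $16$ copies of the elliptic curve $Q(2,1,1)$. On them $-iy$ has eigenvalues $\pm\frac52,\pm\frac32,\pm\frac12,\pm\frac12$, and $d=3-2=1$. This proves (d).

Finally, for $G_2$ we have $\mathfrak k=\mathfrak{su}(2)\oplus\mathfrak{su}(2)$ and $\mathfrak p_{\mathbb C}=S^3\mathbb C^2\otimes\mathbb C^2$. Let $-iy$ have eigenvalues $\pm\lambda$ and $\pm\mu$ on the two copies of $\mathbb C^2$, with $\lambda,\mu\ge0$. The centralizer of $a$ in $\mathfrak k$ is zero, so at least two of the four numbers $|3\lambda\pm\mu|$, $|\lambda\pm\mu|$ equal $1$. Also $\exp(4\pi y)=1$, since the stabilizer of $a$ in $K$ has exponent $2$. This leaves
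$$(\lambda,\mu)=(0,1),\quad(\tfrac12,\tfrac12),\quad(1,2),\quad(1,0).$$
In all four cases $d=0$, and (8) gives the dimensions $1$, $0$, $0$, $-1$. In the first case the whole orbit of $y$, a $2$-sphere, lies in $Y_3$. Hence $Z_3$ is the disjoint union of one sphere and a finite set. This completes the proof of (a). ∎
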